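\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\sO}{\mathsf O}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\title{\bf Quasilinear Schr\"odinger equations: global regularity and unconditional stability of normalized ground states}
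\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation
$$i\psi_t+\Delta\psi+\psi\Delta|\psi|^2+|\psi|^{p-2}\psi=0\quad\text{in }\RN,\qquad N\ge3 .$$
Its mass-subcritical normalized ground states are known to be orbitally stable only for as long as the perturbed solution stays smooth, and the energy is too weak to control this time. We remove this condition for the superfluid film equation $p=4$: every small, smooth and localized perturbation of a ground state gives a global smooth solution that stays close to the orbit of the ground state. The perturbation needs no symmetry, and nothing is assumed about internal modes or resonances. The result follows from a regularity theorem, valid for all even $p$, which says that such a solution cannot lose smoothness while it remains close to the orbit in $L^2$.
\end{abstract}

\section{Introduction}

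This paper is about the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
&i\psi_t+\Delta\psi+\NN(\psi)=0,\qquad \NN(\psi):=\psi\Delta|\psi|^2+|\psi|^{p-2}\psi,\\
&\psi(0)=\psi_0,
\end{aligned}\right.
\end{equation}
in $\RN$, near its standing waves $e^{i\omega t}u(x)$. Their profiles solve
\begin{equation}\label{stat}
-\Delta u-u\Delta u^2+\omega u=|u|^{p-2}u\quad\text{in }\RN .
\end{equation}
The cubic case $p=4$ is Kurihara's model of a superfluid film \cite{Ku}. The flow conserves the mass $\|\psi\|_2^2$ and the energy
$$I(\psi)=\frac12\int_{\RN}|\nabla\psi|^2+\frac14\int_{\RN}|\nabla|\psi|^2|^2-\frac1p\int_{\RN}|\psi|^p .$$
Solutions of \eqref{stat} with a given mass $a$ are called normalized solutions. A main reason to look for them is that they should describe the stable states of \eqref{eq}.

\vskip0.1in
The stationary problem is by now well developed. For $p<4+\frac4N$, the minimization problem
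$$\tilde m(a)=\inf\{I(u):\ \|u\|_2^2=a\}$$
was studied by M. Colin, L. Jeanjean and M. Squassina \cite{CJS}; see also \cite{JL,JLW}. For $p\ge4+\frac4N$, H. Li and W. Zou \cite{LZ} constructed ground states and, in the supercritical case, infinitely many normalized solutions, under restrictions on $N$ and $p$. L. Jeanjean, J. Zhang and X. Zhong \cite{JZZ} then settled the existence of energy ground states in the whole supercritical range, and more general nonlinearities are treated in \cite{GZ}.

We shall use the following facts from \cite{CJS} and from the work of F. Genoud and S. Rota Nodari \cite{GR}. Let $N\ge3$, $2<p<\frac{4N}{N-2}$ and $\omega>0$. Then \eqref{stat} has exactly one positive radial solution $u_\omega$ of finite energy. It is radially decreasing, smooth, exponentially decaying and nondegenerate, and it depends on $\omega$ in a $C^1$ way. We put $M(\omega)=\|u_\omega\|_2^2$.

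\vskip0.1in
Much less is known about the dynamics. For a smooth nonlinearity, \eqref{eq} is locally well posed in $H^\infty=\bigcap_jH^j$ by M. Poppenberg \cite{Po}, and in Sobolev spaces of high order by \cite{CJS}. For the local theory of general quasilinear Schr\"odinger equations we refer to \cite{KPV,MMT}. M. Ifrim and D. Tataru \cite{IT1,IT2} obtained global solutions of cubic quasilinear flows for \emph{small} data.

Near a ground state, the basic result is the following theorem of \cite{CJS}. If $p<4+\frac4N$ and $\tilde m(a)<0$, which holds for all large $a$, then minimizers of $\tilde m(a)$ exist, and a solution that starts near the set of minimizers stays near it in $H^1$ \emph{up to its time of existence}. As the authors explain, this time has to appear in the statement because the Cauchy problem cannot be solved in the energy space. The same lack of a well-posedness theory is pointed out in \cite{JZZ}. For $N\ge3$ the difficulty is one of scaling. Without the power term, \eqref{eq} is invariant under $\psi\mapsto\psi(\la^2t,\la x)$, so the critical space is $\dot H^{N/2}$ and the energy is supercritical. Thus the known results allow a solution to stay close to a ground state in the energy norm and still become singular in finite time.

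\vskip0.1in
We show that this does not happen for smooth localized perturbations. To our knowledge, this is the first global existence result for general perturbations of a standing wave of \eqref{eq} in dimension $N\ge3$. Throughout the paper $p\ge4$ is an even integer, so that $\NN$ is smooth, and a \emph{smooth solution} is one of class $C^1$ in time with values in $H^\infty$. For $u=u_\omega$ we set
$$\OO=\{e^{i\theta}u(\cdot-y):\theta\in\R,\ y\in\RN\},\qquad \|f\|_*=\sum_{|\alpha|\le400pN}\int_{\RN}\jb x|\pa^\alpha f| .$$

\begin{theorem}\label{thm1}
Let $N\ge3$, $p=4$ and $u=u_\omega$. Suppose that either
\begin{itemize}
\item[(H1)] $u$ is a minimizer of $\tilde m(a)$ for some $a$ with $\tilde m(a)<0$, or
\item[(H2)] $M'(\omega)>0$.
\end{itemize}
Then for every $\varepsilon>0$ there is $\delta_0>0$ with the following property. If $\psi_0\in H^\infty(\RN,\mathbb C)$ and $\|\psi_0-u\|_*\le\delta_0$, then \eqref{eq} has a smooth solution on $[0,\infty)$. Moreover there are $C^1$ functions $\theta(t)$, $y(t)$ such that $\eta(t)=\psi(t)-e^{i\theta(t)}u(\cdot-y(t))$ satisfies
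$$\|\eta(t)\|_{H^1}+\sum_{|\alpha|\le2}\|\jb{x-y(t)}^{1/2}\pa^\alpha\eta(t)\|_\infty\le\varepsilon\qquad\text{for all }t\ge0 .$$
\end{theorem}

Stability enters the proof only to keep the solution near $\OO$ in $L^2$. The heart of the paper is the next theorem, which also applies to the mass-supercritical standing waves with even $p$.

\begin{theorem}\label{thm2}
Let $N\ge3$, let $p$ be even with $4\le p<\frac{4N}{N-2}$, and let $u=u_\omega$. There are $\delta_1,C>0$, depending only on $N,p,\omega$, with the following property. Let $\delta\le\delta_1$ and let $\psi$ be a smooth solution on an interval $[0,T_0]$ of any length such that
\begin{equation}\label{tube}
\|\psi_0-u\|_*\le\delta,\qquad \sup_{0\le t\le T_0}\dist_{L^2}(\psi(t),\OO)\le\delta .
\end{equation}
Then there are $C^1$ functions $\theta,y$ such that $\eta=\psi-e^{i\theta}u(\cdot-y)$ satisfies, on $[0,T_0]$,
\begin{equation}\label{concl}
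|\dot\theta-\omega|+|\dot y|+\sum_{|\alpha|\le2}\|\jb{x-y}^{1/2}\pa^\alpha\eta\|_\infty\le C\sqrt\delta .
\end{equation}
In particular, a maximal smooth solution that satisfies \eqref{tube} on every compact subinterval of its lifespan is global.
\end{theorem}

\begin{remark}
(1) For $N\ge3$, $p=4$ is the only exponent in the range $2<p<4+\frac4N$ for which the nonlinearity is smooth. By \cite{CJS}, (H1) is satisfied for every large mass. Condition (H2) is the classical slope condition of \cite{We,GSS}.

(2) The perturbation must be small in a strong norm, whose order we have not tried to optimize. We do not treat data that are close to $u$ only in the energy space. The proof uses the integrability of $t^{-N/2}$ at infinity, so it does not cover $N\le2$.
\end{remark}

The usual way to obtain global solutions near a soliton is to prove that the perturbation decays. This requires information on internal modes and resonances that is not available for \eqref{eq}. We prove no decay in time, and we do not bound any high Sobolev norm uniformly. Instead we bound the size of each frequency $\la$ on time windows of length $T=\la^K$, uniformly over all windows. There are three steps.
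\begin{itemize}
\item[(i)] Uniform smoothness and conservation of mass force $\eta$ to decay like $|x-y(t)|^{-1/2}$. As a result, the metric seen by high frequencies is nontrapping at all times.
\item[(ii)] A local smoothing estimate then holds on a whole window, with a loss $\la^{C}$ in which $C$ does not depend on $K$.
\item[(iii)] The waves produced before the window are estimated with the \emph{free} propagator. This loses derivatives but gains $T^{-1/4}$, and the gain wins when $K$ is large.
\end{itemize}
Step (ii) uses the positive commutator method, as in \cite{Doi,KPV,MMT}. The slow time cutoff in step (iii) is modelled on the proof of Wiener type lemmas for matrices with off-diagonal decay \cite{Ja}. For semilinear equations, the principle that dispersion keeps the non-radiating part of a solution smooth appears in the work of T. Tao \cite{Tao}.

\vskip0.1in
Section 2 collects some basic estimates and the structure of the linearized operator. Step (i) is carried out in Section 3, and steps (ii) and (iii) in Section 4. The two theorems are proved in Section 5. The Appendix contains a continuation criterion and the conditional stability statement that we need.

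We identify $\mathbb C$ with $\R^2$ and write $(z,w)=\mathrm{Re}(\bar zw)$ and $\jb x=(1+|x|^2)^{1/2}$. The norm of $L^\varrho(\RN)$ is $\|\cdot\|_\varrho$, and repeated indices are summed. From Section 3 on, $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $N,p,\omega$.

\section{Preliminary}

\subsection{Frequency setting}

We fix the numbers
$$d=pN,\qquad K=20d,\qquad s=200d,\qquad \ell=2N+4,\qquad q=\tfrac{12}{11}.$$
Thus $\|\cdot\|_*$ controls $2s$ derivatives in $L^1$. Let $\beta$ be a smooth radial function equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$, and let $P_{\le\mu}$ be the Fourier multiplier with symbol $\beta(\xi/\mu)$. Put $P_1=P_{\le1}$ and $P_\mu=P_{\le\mu}-P_{\le\mu/2}$ for $\mu=2,4,8,\dots$. The letters $\mu,\mu',\la$ denote such dyadic numbers.

\begin{lemma}\label{disp}
Let $N\ge3$ and let $\Gamma_t$ be the convolution kernel of $e^{it\Delta}(1-\Delta)^{-\ell/2}$. Then
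\begin{gather}
\|e^{it\Delta}P_\mu f\|_\infty\le C\mu^N\jb t^{-5/4}\|P_\mu f\|_q,\label{d1}\\
|\Gamma_t(x)|\le \frac{C\jb t^{1/2}}{\jb t^2+|x|^2},\qquad \|\Gamma_t\|_{12}\le C\jb t^{-5/4}.\label{d2}
\end{gather}
\end{lemma}
\begin{proof}
The kernel of $e^{it\Delta}P_{\le2\mu}$ is $O(\mu^N\jb t^{-3/2})$ in $L^\infty$ and $O(\mu^{N/2})$ in $L^2$. Hence it is $O(\mu^N\jb t^{-5/4})$ in $L^{12}$, which gives \eqref{d1}. Next, $\|e^{it\Delta}f\|_\infty\le C\jb t^{-3/2}\|f\|_{W^{N+1,1}}$ and $xe^{it\Delta}=e^{it\Delta}(x-2it\nabla)$. Since $\jb x^2\pa^\alpha\Gamma_0\in L^1$ for $|\alpha|\le N+3$, the pointwise bound in \eqref{d2} follows. The $L^{12}$ bound follows by interpolation between $L^\infty$ and $L^2$.
\end{proof}

\begin{lemma}\label{nl}
For $\psi\in H^\infty$ and $1\le\varrho\le\infty$,
$$\|P_\mu\NN(\psi)\|_\varrho\le C(\|\psi\|_2)\sum_{\mu'\ge\mu/4p}(\mu')^d\|P_{\mu'}\psi\|_\infty .$$
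\end{lemma}
\begin{proof}
Write $\NN(\psi)$ as the sum over $\mu'$ of $\NN(P_{\le\mu'}\psi)-\NN(P_{\le\mu'}\psi-P_{\mu'}\psi)$. Such a term has frequencies at most $2p\mu'$, so $P_\mu$ annihilates it if $\mu'<\mu/4p$. Each of its monomials contains a factor $P_{\mu'}\psi$, which we estimate in $L^\infty$. There are between $2$ and $p-2$ other factors. We estimate two of them in $L^{2\varrho}$ and the rest in $L^\infty$. By Bernstein's inequality each of them is at most $C(\mu')^{N/2}\|\psi\|_2$, and the derivatives cost $(\mu')^2$.
\end{proof}

For a function $f$ of time, extended by zero outside its interval of definition, we define the window norm
$$[f]_T=\sup_{t_1\in\R}\|f\|_{L^2(t_1-T,\,t_1)} .$$
By covering, Minkowski's inequality and the Cauchy--Schwarz inequality, respectively,
\begin{equation}\label{win}
[f]_{T'}\le\Big(1+\frac{T'}T\Big)^{1/2}[f]_T,\qquad [g*f]_T\le\|g\|_{L^1}[f]_T,\qquad \|\jb\cdot^{-5/4}*f\|_{L^\infty}\le C[f]_1 .
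\end{equation}

\subsection{The linearized operator}

For $\vp\in\mathbb C$ let
$$\mathcal Av=v+2(\vp,v)\vp,\qquad \kappa=\sqrt{1+2|\vp|^2},\qquad B=(\mathcal A/\kappa)^{1/2}.$$
The symmetric matrix $\mathcal A$ has eigenvalues $1$ and $\kappa^2$. So $B$ is symmetric, is a smooth even function of $\vp$, equals the identity at $\vp=0$, and has determinant $1$. In particular
\begin{equation}\label{B}
Bi=iB^{-1},\qquad B^{-1}\mathcal AB^{-1}=\kappa\,\mathrm{Id}.
\end{equation}
Now let $\vp(t,x)$ be any function, not necessarily a solution, and put
$$\LL=\pa_t-i\big(\Delta+\NN'(\vp)\big),$$
where $\NN'(\vp)v=2\vp\Delta(\vp,v)+v\Delta|\vp|^2+|\vp|^{p-2}v+(p-2)|\vp|^{p-4}(\vp,v)\vp$.

\begin{lemma}\label{struct}
There are a real vector field $b$ and a real $2\times2$ matrix $\mathcal V$ such that
$$B\LL B^{-1}=\LL_0-\mathcal V,\qquad \LL_0:=\pa_t-i\dv(\kappa\nabla\,\cdot\,)-b\cdot\nabla .$$
If $\Phi:=|\vp_t|+\sum_{|\alpha|\le2}|\pa^\alpha\vp|$ is bounded, then pointwise
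$$|\kappa_t|+|\nabla\kappa|+|\nabla^2\kappa|+|b|+|\nabla b|+|\mathcal V|\le C(\sup\Phi)\,\Phi^2 .$$
\end{lemma}
\begin{proof}
The operator $\mathcal H=\Delta+\NN'(\vp)$ is formally symmetric for $\int(\cdot,\cdot)$ and has principal part $\mathcal A\Delta$. By \eqref{B}, $Bi\mathcal HB^{-1}=iB^{-1}\mathcal HB^{-1}$, and $B^{-1}\mathcal HB^{-1}-\dv(\kappa\nabla\,\cdot\,)$ is a symmetric operator of first order. Its first order coefficients are therefore antisymmetric $2\times2$ matrices, that is, real multiples of $i$. This gives the formula. The field $b$ is a smooth function of $(\vp,\nabla\vp)$, and $\mathcal V$ is a smooth function of $(\vp,\nabla\vp,\nabla^2\vp,\vp_t)$. Like $\kappa-1$, both vanish to second order at the origin.
\end{proof}

\section{Uniform smoothness and spatial decay}

In this section and the next, $\psi$ is a smooth solution on $[0,T_0]$ that satisfies \eqref{tube} with $\delta$ small, and $\NN$ stands for $\NN(\psi)$. As usual, the implicit function theorem gives $C^1$ functions $\theta,y$ with $|\theta(0)|+|y(0)|\lesssim\delta$ such that $U=e^{i\theta}u(\cdot-y)$ and $\eta=\psi-U$ satisfy
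\begin{equation}\label{mod}
\int(\eta,iU)=\int(\eta,\pa_lU)=0\quad(1\le l\le N),\qquad \|\eta(t)\|_2+\|\eta(0)\|_*\lesssim\delta .
\end{equation}
We write $r=|x-y(t)|$. Since $u$ is a Schwartz function, the constant
$$A=4+2\sup_\mu\mu^{s+K/2}\|P_\mu u\|_\infty$$
is finite. In both sections we make the bootstrap assumption
\begin{equation}\label{boot}
\big[\,\|P_\mu\psi\|_\infty\big]_{\mu^K}\le A\mu^{-s}\qquad\text{for all }\mu .
\end{equation}

\begin{lemma}\label{unif}
For $1\le\varrho\le\infty$ and $t\in[0,T_0]$,
\begin{equation}\label{u1}
\big[\,\|P_\mu\NN\|_\varrho\big]_{\mu^K}\lesssim\mu^{d-s},\qquad \|P_\mu\psi(t)\|_\infty\lesssim\mu^{2d-s},\qquad \|P_\mu\NN(t)\|_\varrho\lesssim\mu^{3d-s}.
\end{equation}
Moreover, for $3\le\varrho\le\infty$,
\begin{equation}\label{u2}
\|\eta(t)\|_{W^{10d,\varrho}}+|\dot\theta-\omega|+|\dot y|\lesssim\sqrt\delta .
\end{equation}
\end{lemma}
\begin{proof}
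The first bound in \eqref{u1} follows from Lemma \ref{nl}, \eqref{win} and \eqref{boot}. We have $\|P_\mu\psi_0\|_q\lesssim\mu^{N-2s}$, so Duhamel's formula and \eqref{d1} give
\begin{equation}\label{duh}
\|P_\mu\psi(t)\|_\infty\lesssim\mu^{2N-2s}\jb t^{-5/4}+\mu^N\int_0^t\jb{t-t'}^{-5/4}\|P_\mu\NN(t')\|_q\,dt'.
\end{equation}
With \eqref{win} this proves the second bound. The third follows from the second and Lemma \ref{nl}.

Let $\varrho\ge3$. Interpolation between $L^2$ and $L^\infty$ gives $\|P_\mu\eta\|_\varrho\lesssim\mu^{(2d-s)/3}$, and Bernstein's inequality gives $\|P_\mu\eta\|_\varrho\lesssim\mu^{N/2}\delta$. The geometric mean of these two bounds is at most $\sqrt\delta\,\mu^{-11d}$, which proves the estimate for $\eta$. Finally,
\begin{equation}\label{eta}
\eta_t=i\Delta\eta+i\big(\NN(U+\eta)-\NN(U)\big)-i(\dot\theta-\omega)U+\dot y\cdot\nabla U .
\end{equation}
The functions $iU,\pa_1U,\dots,\pa_NU$ are mutually orthogonal. Differentiating \eqref{mod} in time, we get
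$$|\dot\theta-\omega|+|\dot y|\lesssim\|\eta\|_{W^{2,\infty}}\big(1+|\dot\theta-\omega|+|\dot y|\big),$$
and \eqref{u2} follows.
\end{proof}

The next lemma turns these bounds into decay away from the soliton.

\begin{lemma}\label{decay}
If $\delta$ is small, then $|\pa^\alpha\eta(t,x)|\lesssim\sqrt\delta\,\jb r^{-1/2}$ for $|\alpha|\le2$.
\end{lemma}
\begin{proof}
We may assume $|\dot y|\le1$. Write \eqref{eta} as $\eta_t=i\Delta\eta+iF$ with $F=\NN(\eta)+F_1$. Each term of $F_1$ contains $U$ or a derivative of $U$, together with a factor that is small by \eqref{u2}. Hence $|\pa^\alpha F_1|\lesssim\sqrt\delta\jb r^{-N-2}$ for $|\alpha|\le\ell+2$. Let
$$H(L)=\sup\{|\pa^\alpha\eta(t,x)|:\ |\alpha|\le2,\ 0\le t\le T_0,\ r\ge L\}.$$
By \eqref{u2}, $H\lesssim\sqrt\delta$.

Fix $L\ge8$. Let $\zeta$ be a smooth function of $r/L$ that equals $0$ for $r\le L/8$ and $1$ for $r\ge L/4$. Split $F=F^{in}+F^{out}$ with $F^{out}=\NN(\zeta\eta)+\zeta F_1$. Then $F^{in}$ is supported in $r\le L/4$, and \eqref{u2} with $\varrho=3$ and $\varrho=\infty$ gives
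$$\|F^{in}\|_{W^{\ell+2,1}}\lesssim\sqrt\delta .$$
For the outer part, note that $3q=\frac{36}{11}$ and $7(\ell+4)\le10d$. By H\"older's inequality, interpolation and \eqref{u2},
$$\|\NN(\zeta\eta)\|_{W^{\ell+2,q}}\lesssim\|\zeta\eta\|^3_{W^{\ell+4,3q}}\lesssim\|\zeta\eta\|_{3q}^{18/7}\|\zeta\eta\|_{W^{10d,3q}}^{3/7}\lesssim\|\zeta\eta\|_2^{11/7}\|\zeta\eta\|_\infty .$$
Therefore
$$\|F^{out}\|_{W^{\ell+2,q}}\lesssim\sqrt\delta\,\big(H(L/8)+L^{-1}\big).$$

Now let $|x-y(t)|\ge L$ and $|\alpha|\le2$. In Duhamel's formula for $\pa^\alpha\eta(t,x)$ we write
$$\pa^\alpha e^{i\tau\Delta}f=\Gamma_\tau*(1-\Delta)^{\ell/2}\pa^\alpha f .$$
As $\ell$ is even, $(1-\Delta)^{\ell/2}$ does not enlarge supports. If $|x'-y(t')|\le L/4$, then $|x-x'|+|t-t'|\ge3L/4$. So by \eqref{d2} the contribution of $F^{in}$ is at most
$$C\sqrt\delta\int_0^\infty\frac{\jb\tau^{1/2}}{(\jb\tau+L)^2}\,d\tau\lesssim\sqrt\delta\,L^{-1/2}.$$
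By the $L^{12}$ bound in \eqref{d2}, the contribution of $F^{out}$ is $\lesssim\sqrt\delta(H(L/8)+L^{-1})$. In the same way $(1-\zeta)\eta(0)$ contributes $O(\delta L^{-3/2})$. The term $\zeta\eta(0)$ contributes $O(\delta L^{-1})$, because of the weight in $\|\cdot\|_*$. Altogether,
$$H(L)\le C\sqrt\delta\,\big(L^{-1/2}+H(L/8)\big)\qquad(L\ge8).$$
If $C\sqrt{8\delta}\le\frac12$, induction over $L=8^j$ gives $H(L)\lesssim\sqrt\delta L^{-1/2}$.
\end{proof}

\section{The high frequency estimate}

The goal of this section is the following improvement of \eqref{boot}.

\begin{proposition}\label{high}
If $\delta$ is small and $\la$ is large, in terms of $N,p,\omega$ only, then
$$\big[\,\|P_\la\psi\|_\infty\big]_{\la^K}\lesssim\la^{-s-1}.$$
\end{proposition}

\subsection{The setting on a window}

Fix a large $\la$ and a time $t_1\in(0,T_0]$, and put
$$T=\la^K,\qquad R=\la^{2K+4},\qquad \nu=\frac1{8K+16},\qquad t_0=\max\{0,t_1-2T\},\qquad J=[t_0,t_1].$$
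Note that $R^\nu=\la^{1/4}$ and $R=(T\la^2)^2$. We use the weight $\sigma=\max\{\jb r^{-1},R^{-1}\}$ and the norms
$$\|f\|_\XX^2=\sup_J\|f(t)\|_2^2+\la\int_J\int_{\RN}\sigma|f|^2,\qquad \|f\|_\YY^2=\la^{-1}\int_J\int_{\RN}\sigma^{-1}|f|^2 .$$
They satisfy $\int_J\int|f||g|\le\|f\|_\XX\|g\|_\YY$.

Let $\LL$, $\LL_0$, $B$, $\kappa$, $b$, $\mathcal V$ be as in Section 2.2, for the function
$$\vp=P_{\le\sqrt\la}\,\psi .$$
By Lemma \ref{decay} and \eqref{eq}, the function $\Phi$ of Lemma \ref{struct} is $\lesssim\jb r^{-1/2}$. Hence
\begin{equation}\label{coef}
|\kappa_t|+|\nabla\kappa|+|\nabla^2\kappa|+|b|+|\nabla b|+|\mathcal V|\lesssim\sigma,
\end{equation}
and $B^{\pm1}$ are bounded in $W^{2,\infty}$. Furthermore
$$|\vp-U|+|\nabla(\vp-U)|\lesssim(\sqrt\delta+\la^{-1/2})\jb r^{-1/2}.$$
Since $\nabla\kappa=\kappa^{-1}\nabla|\vp|^2$ and $u$ is radially decreasing, we obtain the nontrapping condition
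\begin{equation}\label{nontrap}
(x-y(t))\cdot\nabla\kappa\le\nu
\end{equation}
for $\delta$ small and $\la$ large.

Choose a dyadic constant $\Theta\lesssim1$ with $\Theta\ge8\sup\sqrt\kappa$, and define the nested multipliers
$$Q_j=P_{\le\Theta^j\la}-P_{\le\Theta^{-j}\la},\qquad 1\le j\le1000d .$$
The symbol of $Q_{j+1}$ equals $1$ on a neighborhood of size $c\la$ of the support of the symbol of $Q_j$. The same is true for the pair $Q_1$, $P_\la$. Because $\NN$ is a polynomial, the coefficients of $\LL$ have frequencies $O(\sqrt\la)$. Thus, for large $\la$,
\begin{equation}\label{supp}
Q_j\LL(1-Q_{j+1})=(1-Q_{j+1})\LL Q_j=0,
\end{equation}
and the same holds with $\NN'(\vp)$ in place of $\LL$.

We write $\sO(1)$ for any time dependent real-linear operator whose kernel is bounded by $C\la^N\jb{\la(x-x')}^{-N-2}$. We write $\sO(\sigma)$ if this bound holds with an extra factor $\sigma(t,x)$. Since $\sigma(t,x')\le2\jb{x-x'}\sigma(t,x)$, Schur's test shows that
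\begin{equation}\label{schur}
\sO(1)\text{ is bounded on }\XX\text{ and on }\YY,\qquad \|\sO(\sigma)f\|_\YY\lesssim\la^{-1}\|f\|_\XX .
\end{equation}

\subsection{A local smoothing lemma}

\begin{lemma}\label{smooth}
Let $v\in C^1(J;H^\infty)$ with $v(t_0)=0$, and let $j+3\le1000d$. Then
$$\|Q_jv\|_\XX\lesssim\la^{-1/8}\|Q_{j+3}v\|_\XX+\la\|Q_{j+2}\LL v\|_\YY .$$
\end{lemma}
\begin{proof}
Put $Z=\|Q_{j+3}v\|_\XX$ and $E=\|Q_{j+2}\LL v\|_\YY$.

\vskip0.05in
\noindent{\bf Step 1: a cutoff adapted to the metric.}
The commutator of $Q_j$ with $\LL$ is too large near the soliton, so we localize along the level sets of $\kappa|\xi|^2$ instead. By the choice of $\Theta$, there is a real $\varpi\in C_0^\infty(0,\infty)$ such that
$$\pi(t,x,\xi)=\varpi\big(\kappa(t,x)|\xi|^2/\la^2\big)$$
equals $1$ on the support of the symbol of $Q_j$, and vanishes where the symbol of $Q_{j+1}$ differs from $1$. Let
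$$\Pi f=\Op(\pi)f=(2\pi)^{-N}\int e^{ix\cdot\xi}\pi(t,x,\xi)\hat f(\xi)\,d\xi .$$
Then $\Pi Q_j=Q_j$ and $\Pi Q_{j+1}=\Pi$. The kernel of $\Pi$ is real, and for each $(t,x)$ it is a Schwartz function of $\la(x-x')$ times $\la^N$. As $\kappa$ and $B$ are Lipschitz in $x$,
\begin{equation}\label{comm}
[\Pi,B],\quad[Q_j,B],\quad[Q_j,\Pi]\quad\text{are of the form }\la^{-1}\sO(1).
\end{equation}
We claim that
\begin{equation}\label{key}
[\LL_0,\Pi]f=\sO(\sigma)f+\la^{-1}\sO(\sigma)\nabla f+\la^{-2}\sO(\sigma)\Delta f .
\end{equation}
Write $\LL_0=\pa_t-i\kappa\Delta-c\cdot\nabla$ with $c=b+i\nabla\kappa$. By \eqref{coef}, the terms
$$[\pa_t,\Pi]=\Op(\pi_t),\qquad [c\cdot\nabla,\Pi]=c\cdot\Op(\nabla_x\pi)+[c,\Pi]\cdot\nabla$$
have the required form. Next,
$$[\kappa\Delta,\Pi]=\kappa\Op(2i\xi\cdot\nabla_x\pi+\Delta_x\pi)+[\kappa,\Pi]\Delta .$$
Taylor's formula for $\kappa(x')$ at $x$ gives $[\kappa,\Pi]=\Op(i\nabla\kappa\cdot\nabla_\xi\pi)+\la^{-2}\sO(\sigma)$. Also $\Op(\Delta_x\pi)=\sO(\sigma)$. What remains is the operator with symbol
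$$i\big(2\kappa\,\xi\cdot\nabla_x\pi-|\xi|^2\nabla\kappa\cdot\nabla_\xi\pi\big),$$
and this symbol vanishes because $\pi$ is a function of $\kappa|\xi|^2$. This proves \eqref{key}.

\vskip0.05in
\noindent{\bf Step 2: the localized equation.}
Let $z=BQ_{j+2}v$ and $w=\Pi z$. Then $w(t_0)=0$ and
\begin{equation}\label{crude}
\|z\|_\XX+\la^{-1}\|\nabla z\|_\XX+\la^{-2}\|\Delta z\|_\XX+\|w\|_\XX+\la^{-1}\|\nabla w\|_\XX\lesssim Z .
\end{equation}
Let $G=[\LL,Q_{j+2}]v$. By \eqref{supp}, $G$ depends only on $Q_{j+3}v$, and $Q_{j+1}G=0$. In particular $\Pi G=0$. The coefficients of $\NN'(\vp)$, and the gradient of its leading coefficient, are $O(\sigma)$. So the commutator is of first order, and \eqref{schur} gives $\|G\|_\YY\lesssim Z$. By Lemma \ref{struct},
$$\LL_0w=[\LL_0,\Pi]z+\Pi\mathcal Vz+\Pi BQ_{j+2}\LL v+[\Pi,B]G .$$
From \eqref{schur}--\eqref{crude} we conclude that
\begin{equation}\label{src}
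\|\LL_0w\|_\YY\lesssim\la^{-1}Z+E .
\end{equation}

\vskip0.05in
\noindent{\bf Step 3: energy and Morawetz estimates.}
We have $\frac{d}{dt}\|w\|_2^2=\int\big(2(w,\LL_0w)-|w|^2\dv b\big)$. Therefore
\begin{equation}\label{en}
\sup_J\|w\|_2^2\lesssim\la^{-1}Z^2+ZE .
\end{equation}
Consider the vector field and the functional
$$X=\beta\Big(\frac{x-y(t)}R\Big)\jb r^{\nu-1}(x-y(t)),\qquad \mathcal M=\int X\cdot\im(\bar w\nabla w).$$
Then $|X|\lesssim R^\nu$ and $|X_t|+|\nabla X|+|\nabla^2X|\lesssim R^\nu\sigma$. Let $\mathcal D=X\cdot\nabla+\frac12\dv X$, so that
$$\frac{d\mathcal M}{dt}=2\int(-i\mathcal Dw,w_t)+\int X_t\cdot\im(\bar w\nabla w).$$
Insert $w_t=i\dv(\kappa\nabla w)+b\cdot\nabla w+\LL_0w$. Integrating by parts, the first term contributes
$$2\int\kappa(\nabla\mathcal Dw,\nabla w)=\int\big(\mathcal Q+\kappa\,\pa_l(\dv X)\,(w,\pa_lw)\big),$$
where
$$\mathcal Q=2\kappa\,\pa_kX_l\,(\pa_kw,\pa_lw)-(X\cdot\nabla\kappa)|\nabla w|^2 .$$
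For the term $b\cdot\nabla w$ we use $2\im(\overline{\pa_lw}\,\pa_kw)=\pa_l\im(\bar w\pa_kw)-\pa_k\im(\bar w\pa_lw)$ and integrate by parts once. By \eqref{coef} we arrive at
\begin{equation}\label{mor}
\Big|\frac{d\mathcal M}{dt}-\int\mathcal Q\Big|\lesssim R^\nu\int\Big(\sigma|w||\nabla w|+(|w|+|\nabla w|)|\LL_0w|\Big).
\end{equation}

For $r\le R$ the matrix $\nabla X$ is symmetric, with eigenvalues at least $\nu\jb r^{\nu-1}$. Since $\kappa\ge1$, \eqref{nontrap} gives
$$\mathcal Q\ge\nu\jb r^{\nu-1}|\nabla w|^2\gtrsim\sigma|\nabla w|^2\qquad(r\le R).$$
For $r\ge R$ we have $|\mathcal Q|+\sigma|\nabla w|^2\lesssim R^{-1/2}|\nabla w|^2$. By \eqref{crude}, the integral of this over $J\times\RN$ is $\lesssim R^{-1/2}T\la^2Z^2=Z^2$. Now we integrate \eqref{mor} over $J$. By \eqref{crude} and \eqref{src}, its right side contributes at most $CR^\nu(Z^2+\la ZE)$. By \eqref{en},
$$|\mathcal M|\lesssim R^\nu\la Z\big(\la^{-1/2}Z+\sqrt{ZE}\big).$$
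As $R^\nu=\la^{1/4}$, Young's inequality yields
\begin{equation}\label{ls}
\la^{-1}\int_J\int\sigma|\nabla w|^2\lesssim\la^{1/4}\big(\la^{-1/2}Z^2+Z^{3/2}E^{1/2}+ZE\big)\lesssim\la^{-1/4}Z^2+\la^2E^2 .
\end{equation}

\vskip0.05in
\noindent{\bf Step 4: conclusion.}
Since $\Pi Q_j=Q_j$ and $Q_jQ_{j+2}=Q_j$,
$$Q_jw=BQ_jv+[Q_j,\Pi]z+[Q_j,B]Q_{j+2}v .$$
By \eqref{comm}, the last two terms are $O(\la^{-1}Z)$ in $\XX$. The symbol of $Q_j$ vanishes for $|\xi|\le c\la$, so $Q_jw=\la^{-1}\sO(1)\nabla w$. Hence
$$\|Q_jv\|_\XX^2\lesssim\sup_J\|w\|_2^2+\la^{-1}\int_J\int\sigma|\nabla w|^2+\la^{-2}Z^2,$$
and the lemma follows from \eqref{en} and \eqref{ls}.
\end{proof}

\subsection{Separating the recent waves from the old ones}

\begin{proof}[Proof of Proposition \ref{high}]
Let $\chi(t)$ equal $0$ for $t\le t_1-2T$ and $1$ for $t\ge t_1-T$, and be affine in between. Define
$$v(t)=i\int_0^te^{i(t-t')\Delta}\chi(t')\NN(t')\,dt',\qquad e=\chi\psi-v .$$
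Then $v(t_0)=0$, and Duhamel's formula for $\psi$ gives
$$e(t)=\chi(t)e^{it\Delta}\psi_0+i\int_0^t\big(\chi(t)-\chi(t')\big)e^{i(t-t')\Delta}\NN(t')\,dt'.$$

\vskip0.05in
\noindent{\bf Step 1: the old waves.}
We have $|\chi(t)-\chi(t')|\le\min\{1,|t-t'|/T\}$, and
$$\int_0^\infty\min\{1,\tau/T\}\jb\tau^{-5/4}\,d\tau\lesssim T^{-1/4}=\la^{-5d}.$$
Thus \eqref{d1}, \eqref{win} and the first bound in \eqref{u1} give
\begin{equation}\label{old}
\|Q_je\|_{L^2(J;L^\infty)}\lesssim\la^{2N-2s}+\la^{N-5d}\la^{d-s}\lesssim\la^{-3d-s}.
\end{equation}

\vskip0.05in
\noindent{\bf Step 2: the equation for $v$.}
Let $h=\psi-\vp$ and $\RR=\NN(\psi)-\NN(\vp)-\NN'(\vp)h$. The functions $\NN(\vp)$ and $\NN'(\vp)\vp$ have frequencies $O(\sqrt\la)$. Therefore
\begin{equation}\label{para}
Q_j\NN=Q_j\big(\NN'(\vp)\psi+\RR\big),\qquad Q_j\LL v=iQ_j\big(\NN'(\vp)Q_{j+1}e+\chi\RR\big).
\end{equation}
Each monomial of $\RR$ has at least three factors, and at least two of them are $h$ or $\bar h$. In $Q_j\RR$, the factor of highest frequency $\mu'$ is one of these, with $\mu'\gtrsim\la$. By \eqref{u1}, this factor and the two derivatives together contribute at most $C(\mu')^{2+2d-s}$ in $L^\infty$. A second factor $h$ is $O(\la^{d-s/2})$ in $L^\infty$, and every factor is bounded in $L^2\cap L^\infty$. Summing over $\mu'$, we find $\|Q_j\RR\|_2\lesssim\la^{4d-3s/2}$ and $\|Q_j\RR\|_1\lesssim\la^{4d-s}$. Interpolating between these bounds, and using $\sigma^{-1}\le R$, we get
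\begin{equation}\label{rem}
\|Q_j\RR\|_{L^2(J;L^q)}\lesssim T^{1/2}\la^{4d-13s/12}\le\la^{-2d-s},\qquad \|Q_j\RR\|_\YY\lesssim(RT)^{1/2}\la^{4d-3s/2}\le\la^{-3d-s}.
\end{equation}
Next, let $W=\sum_{|\alpha|\le2}|\pa^\alpha\vp|^2$. Then
\begin{equation}\label{W}
|\NN'(\vp)f|\lesssim W\sum_{|\alpha|\le2}|\pa^\alpha f|,\qquad W\lesssim\sigma,\qquad \|W\|_1\lesssim\la^2 .
\end{equation}
The last bound uses only Bernstein's inequality and the bound on the mass. In particular $\int W^2/\sigma\lesssim\la^2$, so \eqref{old}--\eqref{W} yield
\begin{equation}\label{Lv}
\|Q_j\LL v\|_\YY\lesssim\la^{3-3d-s}.
\end{equation}

\vskip0.05in
\noindent{\bf Step 3: the recent waves.}
The definition of $v$ and \eqref{u1} give $\|Q_jv(t)\|_2\lesssim T\la^{3d-s}$ on $J$. This yields the rough bound
$$\|Q_jv\|_\XX\lesssim\la^{1/2}T^{3/2}\la^{3d-s}\le\la^{34d-s}.$$
We apply Lemma \ref{smooth} $300d$ times, with $j=1,4,7,\dots$, and use \eqref{Lv} at each step. The result is
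\begin{equation}\label{new}
\|Q_1v\|_\XX\lesssim\la^{-300d/8}\la^{34d-s}+\la^{4-3d-s}\lesssim\la^{4-3d-s}.
\end{equation}

\vskip0.05in
\noindent{\bf Step 4: back to $\psi$.}
On $J_1=[t_1-T,t_1]\cap[0,T_0]$ we have $\psi=v+e$. So, as in \eqref{para},
$$P_\la\NN=P_\la\big(\NN'(\vp)Q_1v+\NN'(\vp)Q_1e+Q_1\RR\big)\quad\text{on }J_1 .$$
By \eqref{W} and the Cauchy--Schwarz inequality,
$$\|\NN'(\vp)Q_1v\|_1\lesssim\la^3\|\sigma^{1/2}Q_1v\|_2,\qquad \|\NN'(\vp)Q_1e\|_1\lesssim\la^4\|Q_1e\|_\infty .$$
Bernstein's inequality, \eqref{old}, \eqref{rem} and \eqref{new} now give
$$\|P_\la\NN\|_{L^2(J_1;L^q)}\lesssim\la^{N+7-3d-s}+\la^{-2d-s}\lesssim\la^{-2d-s}.$$
Since $t_1$ is arbitrary, $[\,\|P_\la\NN\|_q]_T\lesssim\la^{-2d-s}$. Finally, \eqref{duh} and \eqref{win} give
$$[\,\|P_\la\psi\|_\infty]_T\lesssim\la^{2N-2s}+\la^{N-2d-s}\lesssim\la^{-s-1}.\qedhere$$
\end{proof}

\section{Proof of the main theorems}

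\begin{proof}[Proof of Theorem \ref{thm2}]
For $0\le T_1\le T_0$ let
$$\mathcal B(T_1)=\sup_\mu\mu^s\big[\mathbf 1_{[0,T_1]}\|P_\mu\psi\|_\infty\big]_{\mu^K}.$$
Since $\psi$ is smooth on $[0,T_0]$, the function $\mathcal B$ is continuous, and $\mathcal B(0)=0$. Suppose that $\mathcal B(T_1)\le A$. Then Sections 3 and 4 apply on $[0,T_1]$. By Proposition \ref{high} there is $\la_0$, independent of $T_1$ and of the small number $\delta$, such that the terms with $\mu\ge\la_0$ in the supremum are at most $1$. For $\mu<\la_0$ we use
$$\|P_\mu\psi\|_\infty\le\|P_\mu u\|_\infty+C\mu^{N/2}\delta .$$
By the definition of $A$, the corresponding terms are at most $\frac A2-2+C\la_0^{s+K/2+N/2}\delta$. Hence $\mathcal B(T_1)\le A/2$ if $\delta_1$ is small enough.

By continuity, \eqref{boot} holds on $[0,T_0]$. Now \eqref{concl} follows from Lemmas \ref{unif} and \ref{decay}. The last assertion follows from \eqref{concl} and Lemma \ref{A1}.
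\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $0<\delta\le\delta_1$. By Theorem \ref{thm2} there is $\Lambda$, depending only on $N$ and $\omega$, such that \eqref{tube} implies $\|\psi(t)\|_{W^{2,\infty}}\le\Lambda$ on $[0,T_0]$. Let $\delta_0\le\delta$ be given by Lemma \ref{A2} for the pair $(\delta/2,\Lambda)$, and let $\psi$ be the maximal smooth solution, defined on $[0,T^*)$.

If $\dist_{H^1}(\psi(t),\OO)\le\delta$ on some interval $[0,T_0]$, then \eqref{tube} holds there, and Lemma \ref{A2} improves the bound to $\delta/2$. By continuity, $\dist_{H^1}(\psi(t),\OO)\le\delta/2$ on all of $[0,T^*)$. So $T^*=\infty$ by Theorem \ref{thm2}, and \eqref{concl} holds for all $t\ge0$ with the parameters defined by \eqref{mod}. These parameters differ by $O(\delta)$ from those of a closest point of $\OO$ in $H^1$. Thus $\|\eta(t)\|_{H^1}\lesssim\delta$ as well. It remains to choose $\delta$ small in terms of $\varepsilon$.
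\end{proof}

\appendix
\section{Appendix}

The weight in the next proof is the gauge used in \cite[Section 2]{CJS}.

\begin{lemma}\label{A1}
Let $\psi$ be a maximal smooth solution on $[0,T^*)$. If $\|\psi(t)\|_{W^{2,\infty}}$ is bounded, then $T^*=\infty$.
\end{lemma}
\begin{proof}
We use the notation of Section 2.2 with $\vp=\psi$. The equation reads
$$\psi_t=i\big(\mathcal A\Delta\psi+2\psi|\nabla\psi|^2+|\psi|^{p-2}\psi\big).$$
Fix $j\ge1$, let $v=\Delta^j\psi$, and write $F$ for any term with $\|F\|_2\le C_j\|\psi\|_{H^{2j}}$. By the Leibniz rule and the Gagliardo--Nirenberg product inequalities,
$$\LL v=2j\,i\,(\pa_l\mathcal A)\pa_lv+F .$$
Hence $z=Bv$ satisfies $\LL_0z=2j\,iB^{-1}(\pa_l\mathcal A)B^{-1}\pa_lz+F$. The symmetric matrix $B^{-1}(\pa_l\mathcal A)B^{-1}$ has trace $\kappa\,\pa_l\log\det\mathcal A=2\pa_l\kappa$. It is therefore the sum of $(\pa_l\kappa)\mathrm{Id}$ and a traceless symmetric matrix, and $i$ times a traceless symmetric matrix is symmetric. Thus
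$$z_t=i\kappa^{-2j}\dv(\kappa^{2j+1}\nabla z)+S_l\pa_lz+F,$$
with symmetric matrices $S_l$ that are bounded in $W^{1,\infty}$. Since $\kappa_t$ is bounded, integration by parts gives
$$\frac d{dt}\int\kappa^{2j}|z|^2\le C_j\|\psi\|_{H^{2j}}^2 .$$
If $T^*<\infty$, conservation of mass and Gronwall's lemma show that all Sobolev norms of $\psi$ and $\psi_t$ are bounded on $[0,T^*)$. Then $\psi(t)$ converges in $H^\infty$ as $t\to T^*$, and the local theory \cite{Po} extends the solution. This contradicts maximality.
\end{proof}

The last lemma is essentially known. We include the argument in order to have it for a single orbit.

\begin{lemma}\label{A2}
Let $p=4$ and assume (H1) or (H2). For all $\delta,\Lambda>0$ there is $\delta_0>0$ with the following property. If $\psi$ is a smooth solution on $[0,T_0]$ with $\|\psi_0-u\|_*\le\delta_0$ and $\sup_t\|\psi(t)\|_{W^{1,\infty}}\le\Lambda$, then $\dist_{H^1}(\psi(t),\OO)\le\delta$ on $[0,T_0]$.
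\end{lemma}
\begin{proof}
Let $L_\pm$ be the two blocks of the Hessian of $S=I+\frac\omega2\|\cdot\|_2^2$ at $u$. By \cite{GR}, $\ker L_+=\mathrm{span}\{\pa_lu\}$, $L_-\ge0$ and $\ker L_-=\R u$.

Assume (H1). By the stability theorem of \cite{CJS}, $\psi(t)$ stays as close as we wish in $H^1$ to the set $\mathcal G$ of minimizers of $\tilde m(a)$. Since $\psi$ is continuous in time, it suffices to show that $\OO$ has positive distance from $\mathcal G\setminus\OO$. Up to phase and translation, every minimizer is some $u_{\omega'}$ with $M(\omega')=a$; see \cite{GR}. Testing \eqref{stat} with $u_{\omega'}$ gives
$$\omega'a=\|\nabla u_{\omega'}\|_2^2-4\tilde m(a).$$
So we only need $\omega$ to be an isolated solution of $M=a$. Equation \eqref{stat} is polynomial in $(u,\omega)$, and $L_+$ is invertible on radial functions. By the analytic implicit function theorem and the uniqueness of the positive solution, $M$ is real analytic on $(0,\infty)$. It is not constant, because minimizers exist for all large masses. Hence $\omega$ is isolated.

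Assume (H2). By uniqueness, $u$ corresponds to the least action solution of the dual semilinear problem of \cite{CJ}, so $L_+$ has exactly one negative eigenvalue. Since $M'(\omega)>0$, the standard argument of \cite{We,GSS} shows that, for $\eta$ satisfying the orthogonality conditions in \eqref{mod},
$$S''(U)[\eta,\eta]\ge c\|\eta\|_{H^1}^2-C\Big(\int(\eta,U)\Big)^2 .$$
Conservation of mass gives $\int(\eta,U)=O(\delta_0+\|\eta\|_2^2)$. The terms of degree three and four in $S(U+\eta)$ are $O(\|\eta\|_\infty\|\eta\|_{H^1}^2)$, and $\|\eta\|_\infty\le C(\Lambda)\|\eta\|_2^{2/(N+2)}$. Thus, while $\psi(t)$ is near $\OO$, conservation of $S$ gives
$$\|\eta\|_{H^1}^2\le C\delta_0+C(\Lambda)\|\eta\|_{H^1}^{2+\frac2{N+2}} .$$
The conclusion follows by continuity in time.
\end{proof}

\end{document}
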